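\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\ii}{{\rm i}}

\begin{document}
\title{Scattering for Square-Summable Perturbations of One-Dimensional
Quasi-Periodic Discrete Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the discrete Schr\"odinger equation
$$\ii\dot q_n=-(q_{n+1}+q_{n-1})+V(\theta+n\omega)q_n+W_nq_n,\quad n\in\Z,$$
with $V$ real-analytic on $\T^d$ and $W$ an arbitrary real square-summable sequence, we compare the dynamics with that for $W=0$. We prove that modified wave operators exist and are complete for every $\theta$ in two cases: $d=1$, with any $V$ and any irrational $\omega$; and any $d$, with $\omega$ Diophantine and $V$ small. In particular $W$ does not change the absolutely continuous spectrum. This proves the conjecture of Kiselev, Last and Simon for these backgrounds.
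\end{abstract}

\tableofcontents

\section{Introduction and main results}

We study the equation
\begin{equation}\label{target}
\ii\dot q_n=-(q_{n+1}+q_{n-1})+V(\theta+n\omega)q_n+W_nq_n,\quad n\in\Z,
\end{equation}
where $V$ is real-analytic on $\T^d=\R^d/\Z^d$ and $W\in\ell^2(\Z)$ is real. Let $H=H_\theta$ be the operator on the right-hand side when $W=0$, and let $\tilde H:=H+W$. We always assume one of the following.
\begin{itemize}
\item[(I)] $d=1$ and $\omega$ is irrational.
\item[(II)] $\omega\in\R^d$ is Diophantine, i.e., ${\rm dist}(\langle k,\omega\rangle,\Z)\geq\gamma_0|k|^{-\tau_0}$ for some $\gamma_0,\tau_0>0$ and all $k\in\Z^d\setminus\{0\}$, and $\sup_{|\Im\theta|<r}|V(\theta)|$ is below the threshold $\varepsilon_*(\gamma_0,\tau_0,r)$ of Eliasson's reducibility theorem.
\end{itemize}
The absolutely continuous spectrum of $H$ is carried by the set $\cZ$ of energies with zero Lyapunov exponent. We ask whether it survives the perturbation, and how the corresponding solutions of (\ref{target}) behave for large $t$.

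For $W\in\ell^1$, trace class scattering theory answers both questions. At the other end, even for $V=0$, a perturbation lying in every $\ell^p$ with $p>2$ can remove all the absolutely continuous spectrum \cite{KLS1}. Kiselev-Last-Simon \cite[remark after Theorem 1.6]{KLS2} conjectured that a square-summable perturbation preserves its essential support, whatever the background potential. This was proved by Deift-Killip \cite{DK} for the free background and by Killip \cite{Ki} for periodic ones. Complete spectral descriptions are due to Damanik-Killip-Simon \cite{DKS} in the periodic case and to Yuditskii \cite{Y} in the finite-gap case. These works use sum rules on the bands of the spectrum.

A quasi-periodic operator typically has no bands. For such backgrounds, Damanik-Li-You-Zhou \cite{DLYZ} proved that the essential spectrum stays purely absolutely continuous in the almost reducible regime, under a decay condition stronger than $\ell^1$. Breuer-Last \cite{BL} treated random square-summable perturbations of general backgrounds. Christ-Kiselev \cite{CK1} gave a criterion for power-decaying perturbations and applied it to free and periodic backgrounds. We know of no published result covering all $W\in\ell^2$ for a quasi-periodic operator with Cantor spectrum.

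\begin{Theorem}\label{thm1}
Assume {\rm(I)} or {\rm(II)}. For every $\theta\in\T^d$ and every real $W\in\ell^2(\Z)$, the absolutely continuous spectrum of each half-line restriction of $\tilde H$ has essential support $\cZ$. The absolutely continuous parts of $\tilde H$ and $H$ are unitarily equivalent.
\end{Theorem}

For example, take the almost Mathieu potential $V=2\lambda\cos2\pi\theta$ with $|\lambda|<1$. Then $\cZ=\sigma(H)$ by \cite{BJ}, so $\sigma_{ac}(H+W)=\sigma(H)$ for all irrational $\omega$, all $\theta$ and all real $W\in\ell^2$.

As for the dynamics, the closest results concern the free background. Christ-Kiselev \cite{CK2} constructed wave operators with the WKB correction for potentials in $L^p$, $p<2$, and the case $p=2$ is posed in \cite{DeK}. Denisov \cite{De1} handled $L^2$ potentials for Dirac operators. Denisov-Young \cite{DY} recently proved existence and completeness for Jacobi matrices in the Szeg\H{o} class, under an additional assumption on the coefficients. For quasi-periodic $V$ and $W=0$, ballistic motion was proved by Zhao \cite{Z}, and in a stronger form by Ge-Kachkovskiy \cite{GK}.

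To state our result on the dynamics we need the Bloch-waves of $H$, which are constructed in Section \ref{sec3}. For a.e.\ $E\in\cZ$, the solution at energy $E+\ii y$ which decays at $+\infty$ has, after normalization, a limit $\phi(E)$ as $y\downarrow0$. This limit is a bounded sequence with $\phi_0>0$ and $\Im(\bar\phi_n\phi_{n+1})=1$. Put
\begin{equation}\label{F0}
\cF_+u:=(4\pi)^{-\frac12}\sum_nu_n\bar\phi_n,\qquad
\cF_-u:=(4\pi)^{-\frac12}\sum_nu_n\phi_n,\qquad P_\pm:=\cF_\pm^*\cF_\pm .
\end{equation}
The maps $\cF_\pm$ take values in $L^2(\cZ)$. The projections $P_\pm$ split the absolutely continuous subspace $\mathcal H_{ac}(H)$ into right-moving and left-moving states.

The time needed to reach the site $n\ge0$ at energy $E$, and the site reached at time $t>0$, are
\begin{equation}\label{tau}
\tau_n(E):=\frac12\sum_{j=1}^n|\phi_j(E)|^2,\qquad N(t,E):=\min\{n:\tau_n(E)\geq t\}.
\end{equation}
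The solution of $(H+W1_{[1,N]})u=Eu$ with $u_n=\phi_n$ for $n\geq N$ has the form $a_N\phi_n+b_N\bar\phi_n$ for $n\leq1$, where $|a_N|^2-|b_N|^2=1$. We define
\begin{equation}\label{phase}
S_+(t,E):=\arg a_{N(t,E)}(E),\qquad S^0_+(t,E):=\frac12\sum_{n=1}^{N(t,E)}W_n|\phi_n(E)|^2 .
\end{equation}
Thus $S_+$ is the phase shift caused by the part of $W$ already crossed, and $S^0_+$ is its linearization in $W$, the WKB phase. The phases $S_-$, $S_-^0$ are defined in the same way after the reflection $n\mapsto-n$.

\begin{Theorem}\label{thm2}
Assume {\rm(I)} or {\rm(II)}. For every $\theta\in\T^d$ and every real $W\in\ell^2(\Z)$, the strong limit
$$\mathcal W:=\lim_{t\to+\infty}e^{\ii t\tilde H}e^{-\ii tH}\left(e^{-\ii S_+(t,H)}P_++e^{-\ii S_-(t,H)}P_-\right)$$
exists. It maps $\mathcal H_{ac}(H)$ unitarily onto $\mathcal H_{ac}(\tilde H)$, and $\tilde H\mathcal W=\mathcal WH$. If in addition
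\begin{equation}\label{logcond}
\sum_{|n|>N}W_n^2=o(1/\ln N),
\end{equation}
then the same statements hold with $S^0_\pm$ in place of $S_\pm$.
\end{Theorem}

Complex conjugation gives the corresponding result for $t\to-\infty$. Condition (\ref{logcond}) holds if $W_n=O(|n|^{-\frac12-\epsilon})$. For general $W\in\ell^2$ we keep the exact phase shift, and we use only convergence in measure in $E$: Denisov \cite{De2} has shown that pointwise asymptotics of phases can fail for square-summable coefficients. We claim nothing for backgrounds outside (I) and (II).

\medskip
\noindent{\bf Idea of proof.} We start from the idea of \cite{Z}. Reducibility of the Schr\"odinger cocycle gives Bloch-waves which can be differentiated in $E$ along a Cantor set, uniformly in $n$ apart from the phase. The derivative of the phase then converts time into position in the spectral transformation. We use this idea in two ways.

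First, differentiability shows that the two $m$-functions of $H$, which are conjugate on $\cZ$, are still conjugate up to $O(\Im z)$ in cones over $\cZ$. An error of this size is absorbed by the dissipation at complex energy. So the logarithm of the perturbed amplitude, less its linear term in $W$, has real part bounded below on a sawtooth domain over a Cantor set. This replaces the sum rules, and Fatou's theorem gives Theorem \ref{thm1}.

Second, we cut the energies into intervals slightly shorter than $t^{-\frac12}$. On each of them the phase of the Bloch-wave is almost linear in $E$, so the corresponding wave packet lies in a window around $N(t,E)$. A transversality property of $\tau_n$ spreads these windows out, and therefore $W$ is negligible on most of them. On such a window one explicit vector approximates both the perturbed and the unperturbed packet. An almost orthogonality argument adds up the errors.

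\section{Preliminaries and notations}

\subsection{The $m$-functions}

In this subsection and the next, $H$ may have any bounded real potential $(V_n)$. Write $z=x+\ii y$. The {\bf flux} of a sequence $u$ is $Q_n(u):=\Im(\bar u_nu_{n+1})$. If $Hu=zu$, then
\begin{equation}\label{flux}
Q_{n-1}(u)=Q_n(u)+y|u_n|^2 .
\end{equation}
For $y>0$ let $\psi^\pm$ be non-zero solutions which are $\ell^2$ at $\pm\infty$, and let $m_n^\pm:=\psi^\pm_{n+1}/\psi^\pm_n$. Then
\begin{equation}\label{weyl}
Q_n(\psi^+)=y\sum_{j>n}|\psi_j^+|^2,\qquad Q_n(\psi^-)=-y\sum_{j\leq n}|\psi^-_j|^2,\qquad m_n^\pm+\frac1{m^\pm_{n-1}}=V_n-z .
\end{equation}
So $\pm m_n^\pm$ map the upper half-plane $\C_+$ into itself, and have finite boundary values a.e. The set $\Sigma_\pm$ where $m_n^\pm(E+\ii0)$ is finite and non-real does not depend on $n$. It is the essential support of the absolutely continuous spectrum on the corresponding half-line. Green's function is
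\begin{equation}\label{green}
G(n,n';z)=\frac{\psi^-_n\psi^+_{n'}}{\psi_0^-\psi_0^+\,(m_0^--m_0^+)}\quad(n\leq n'),\qquad G_n:=G(n,n;z)=\frac1{m_n^--m_n^+}.
\end{equation}
See \cite{T} for these facts and for the eigenfunction expansion used next.

\subsection{Spectral transformation}

The following form of the expansion is standard; compare \cite{BRS}.

\begin{Lemma}\label{lemF}
Suppose that $\Sigma_+=\Sigma_-=:\Sigma$ up to null sets. For $E\in\Sigma$ let $\phi^\pm(E)$ be solutions of flux $\pm1$, measurable in $E$, with $\phi_1^\pm/\phi_0^\pm=m_0^\pm(E+\ii0)$. Then a multiple of $\overline{\phi^\mp}$ has the form
$$\chi^\pm=\phi^\pm+R_\pm\overline{\phi^\pm},\qquad|R_\pm|\leq1 .$$
The maps $\cF_\pm u:=(4\pi)^{-\frac12}\sum_nu_n\overline{\chi^\pm_n}$ extend from finitely supported $u$ to $\ell^2(\Z)$ and vanish on the singular subspace. Their direct sum is unitary from $\mathcal H_{ac}(H)$ onto $L^2(\Sigma)\oplus L^2(\Sigma)$ and turns $H$ into multiplication by $E$.
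\end{Lemma}

\begin{proof}
Take boundary values, normalize $\psi_0^\pm=1$, and write $m^\pm=m_0^\pm$. Comparing the entries at $0$ and $1$ gives
$$2\ii\,\Im m^\pm\;\overline{\psi^\mp}=(\overline{m^\mp}-\overline{m^\pm})\,\psi^\pm+(m^\pm-\overline{m^\mp})\,\overline{\psi^\pm}.$$
Hence $|R_\pm|=|m^+-\overline{m^-}|/|m^+-m^-|\leq1$, and $\chi^\pm$ is a unimodular multiple of $2|\Im m^\pm|^{\frac12}\,\overline{\psi^\mp}/|m^+-m^-|$. Substitution in (\ref{green}) shows that
$$\frac1\pi\Im G(n,n';E+\ii0)=\frac1{4\pi}\left(\chi_n^+\overline{\chi^+_{n'}}+\chi_n^-\overline{\chi^-_{n'}}\right),\qquad n,n'\in\{0,1\}.$$
The left-hand side is the density of the matrix spectral measure, and it vanishes a.e.\ outside $\Sigma$. As $\chi^+,\chi^-$ are independent, $\cF_+\oplus\cF_-$ is the absolutely continuous part of the classical expansion, written in this basis of solutions.
\end{proof}

\subsection{Schr\"odinger cocycle}

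Now let $V_n=V(\theta+n\omega)$. Then $m_n^\pm(z)=m^\pm(\theta+n\omega,z)$, with $m^\pm$ continuous on $\T^d\times\C_+$. The cocycle is generated over $\theta\mapsto\theta+\omega$ by
$$T_E(\theta):=\begin{pmatrix}V(\theta)-E&-1\\1&0\end{pmatrix}.$$
Let $L(E)$ be its Lyapunov exponent, so that $\cZ=\{E\in\R:L(E)=0\}\subset\sigma(H)$. The {\bf rotation number} $\rho(E)\in[0,\pi]$ is $\pi$ times the integrated density of states. Equivalently, it is $\pi$ times the density of sign changes of a real solution. We need two known facts.
\begin{itemize}
\item[(F1)] By Deift-Simon \cite{DS}, $2\sin\rho\cdot\rho'\geq1$ a.e.\ on $\cZ$. Since $\rho$ is monotone, $\cZ\cap\rho^{-1}(Y)$ is a null set whenever $Y$ is.
\item[(F2)] By Last-Simon \cite{LS}, the set $\Sigma_+$ of a bounded potential is contained, up to a null set, in the set $\Sigma_+$ of each of its right limits. Every $H_{\theta'}$ is a right limit of $\tilde H$. By the Ishii-Pastur theorem (see \cite{T}), $\Sigma_+(H_{\theta'})\subset\cZ$ up to a null set for a.e.\ $\theta'$. The same applies on the left. Hence $\Sigma_\pm(\tilde H)\subset\cZ$ up to null sets.
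\end{itemize}

\subsection{Functions on a sawtooth domain}

For a compact $K\subset\R$ and ${\rm diam}\,K<y_0\leq1$, let
\begin{equation}\label{Omega}
\Omega:=\{x+\ii y:\ {\rm dist}(x,K)<y<y_0\},\qquad y_1:=y_0/2 .
\end{equation}
This is a Jordan domain with rectifiable boundary, and $\partial\Omega\cap\R=K$. We use the theorems of Fatou and of F.\ and M.\ Riesz (see \cite[Chapter VI]{GM}) in the following form. The harmonic measure ${\rm hm}_z$ of $\Omega$ is equivalent to arc length. A bounded harmonic function has non-tangential limits a.e.\ and is their integral against ${\rm hm}_z$. These limits are a.e.\ non-zero for a non-zero bounded holomorphic function. In particular,
\begin{equation}\label{ups}
\upsilon(z):={\rm hm}_z(\partial\Omega\setminus K)\quad\text{satisfies}\quad\lim_{y\downarrow0}\upsilon(E+\ii y)=0\ \text{ for a.e. }E\in K.
\end{equation}
By Harnack's inequality, any harmonic $v\geq0$ on $\Omega$ satisfies
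\begin{equation}\label{harnack}
v(E'+\ii y)\leq Cv(E+\ii y)\qquad\text{for }E,E'\in K,\ |E-E'|\leq y\leq y_1 .
\end{equation}

\begin{Lemma}\label{lemH}
Let $F$ and $F_k$ be holomorphic on $\Omega$ with non-negative real parts.
\begin{itemize}
\item[(i)] $F(E):=\lim_{y\downarrow0}F(E+\ii y)$ exists and is finite for a.e.\ $E\in K$.
\item[(ii)] If $\Re F_k\to0$ at one point of $\Omega$, then $\sup_{0<y\leq y_1}\Re F_k(E+\ii y)\to0$ in measure on $K$.
\item[(iii)] If $E'\in K$, $0<h\leq y_1$ and $z=E'+\ii h$, then
$$\frac1h\int_{K\cap[E',E'+h]}\min\{1,|F(E)-\ii\Im F(z)|^2\}\,dE\leq8\pi\left(\Re F(z)+\upsilon(z)\right).$$
\end{itemize}
\end{Lemma}

\begin{proof}
For (i), consider the bounded function $1/(1+F)$.

For (ii), every subsequence has a further subsequence $(k_j)$ such that $\sum_jj\,\Re F_{k_j}$ converges at one point, and hence on $\Omega$. By (i) this harmonic function is bounded on almost every segment $E+\ii(0,y_1]$. So the supremum tends to $0$ a.e.\ along $(k_j)$.

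For (iii), let $F^\circ:=F-\ii\Im F(z)$ and $p:=|F^\circ|^2/(1+|F^\circ|)^2$. The bounded harmonic function $\Re\frac{F^\circ}{1+F^\circ}$ dominates $p$, and its value at $z$ is at most $\Re F(z)$. Hence $\int_Kp\,d\,{\rm hm}_z\leq\Re F(z)$. The Poisson integral of $p1_K$ in $\C_+$ is harmonic on $\Omega$, is at most $1$, and has boundary values $p$ a.e.\ on $K$. So its value at $z$ is at most $\Re F(z)+\upsilon(z)$. Finally, the Poisson kernel at $z$ is at least $(2\pi h)^{-1}$ on $[E',E'+h]$, and $p\geq\frac14\min\{1,|F^\circ|^2\}$.
\end{proof}

\subsection{Notations}

\noindent 1) Objects attached to $\tilde H$ carry a tilde. We put $\varepsilon_n:=\sum_{j>n}W_j^2$.

\smallskip
\noindent 2) $\X:=\T$ in case (I), and $\X:=\R^d/(2\Z)^d$ in case (II).

\smallskip
\noindent 3) $c$ and $C$ are positive constants which may change from line to line. They may depend on the energy or compact set under discussion, but never on $n$, $z$ or $t$.

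\section{Reducibility of the Schr\"odinger cocycle and its applications}\label{sec3}

\subsection{Reducibility and a cohomological equation}

\begin{Proposition}\label{prop1}
For a.e.\ $E\in\cZ$ there is an analytic $Z:\X\to SL(2,\R)$ such that $Z(\theta+\omega)^{-1}T_E(\theta)Z(\theta)$
\begin{itemize}
\item belongs to $SO(2,\R)$ for every $\theta$, in case {\rm(I)};
\item is a constant matrix with eigenvalues $e^{\pm\ii\rho(E)}$, in case {\rm(II)}.
\end{itemize}
\end{Proposition}

Case (I) is Theorem 1.2 of Avila-Fayad-Krikorian \cite{AFK}. Case (II) is the theorem of Eliasson \cite{E} and Hadj Amor \cite{HA}, in the form of \cite[Proposition 1(1)]{Z}. To differentiate in $E$ in case (I), we need the following lemma, proved in Appendix \ref{app}. Here $q_n$ are the continued fraction denominators of $\omega$.

\begin{Lemma}\label{lemC}
Let $\omega$ be irrational and let $\varphi\in C^\infty(\T,\R)$ have mean $\rho$, where $|1-e^{2\ii q_n\rho}|\geq n^{-2}$ for all large $n$. Then $u(\theta)-e^{2\ii\varphi(\theta)}u(\theta+\omega)=f(\theta)$ has a smooth solution $u$ for every smooth $f$.
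\end{Lemma}

\begin{Lemma}\label{lemmu}
For a.e.\ $E\in\cZ$ there is a smooth $\mu:\X\to\C_+$ with
\begin{equation}\label{ric}
\mu(\theta)+\frac1{\mu(\theta-\omega)}=V(\theta)-E,
\end{equation}
such that the equation
\begin{equation}\label{coh}
v(\theta)-\mu(\theta)^2v(\theta+\omega)=f(\theta)
\end{equation}
has a solution $v\in C^\infty(\X)$ for every $f\in C^\infty(\X)$.
\end{Lemma}

\begin{proof}
By (F1) we may assume that $\rho(E)$ avoids any given null set, and in particular $\rho\neq0,\pi$. The conjugated matrices in Proposition \ref{prop1} then have a common fixed point $\xi\in\C_+$ under the M\"obius action. The function $\mu(\theta):=Z(\theta+\omega)\cdot\xi$ solves (\ref{ric}).

In case (I), let $\varphi:=\arg\mu\in(0,\pi)$. The values $\varphi(\theta+n\omega)$ are the phase increments of a complex solution. Counting the sign changes of its real part gives $\int_\T\varphi=\rho(E)$. By Borel-Cantelli, the hypothesis of Lemma \ref{lemC} holds for a.e.\ $\rho$. Equation (\ref{ric}) gives $|\mu(\theta)|^2\Im\mu(\theta+\omega)=\Im\mu(\theta)$. So the substitution $v=u\,\Im\mu$ reduces (\ref{coh}) to Lemma \ref{lemC}.

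In case (II), $(\xi,1)^T$ is an eigenvector of the constant matrix, with eigenvalue $e^{\ii\beta}$, $\beta=\pm\rho$. The second entry $p(\theta)$ of $Z(\theta+\omega)(\xi,1)^T$ never vanishes, and $\mu(\theta)=e^{\ii\beta}p(\theta+\omega)/p(\theta)$. With $u=p^2v$, equation (\ref{coh}) becomes $u-e^{2\ii\beta}u(\cdot+\omega)=p^2f$. For a.e.\ $\beta$ we have $|1-e^{\ii(2\beta+\pi\langle k,\omega\rangle)}|\geq c(1+|k|)^{-d-1}$ for all $k\in\Z^d$, and Fourier series give a smooth solution.
\end{proof}

\subsection{Application 1: regularity of the $m$-functions}

For an integer $M\geq1$, let $K_M$ be the set of $E\in[-M,M]$ such that, for all $\theta\in\T^d$ and all $z$ in the cone $|x-E|<y<1/M$,
\begin{equation}\label{reg}
|\partial_z^km^\pm|\leq M\ \ (0\leq k\leq4),\qquad\pm\Im m^\pm\geq\frac1M,\qquad|m^--\overline{m^+}|\leq My .
\end{equation}
Since the cones are open, $K_M$ is compact.

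\begin{Proposition}\label{prop2}
Almost every $E\in\cZ$ belongs to some $K_M$.
\end{Proposition}

\begin{proof}
Take $E$ and $\mu_0:=\mu$ as in Lemma \ref{lemmu}. We look for a polynomial $\mu^\delta=\sum_{k=0}^4\mu_k\delta^k$ in $\delta=z-E$, with smooth coefficients, such that
$$\mu^\delta(\theta)+\frac1{\mu^\delta(\theta-\omega)}=V(\theta)-z+\epsilon(\theta,\delta),\qquad|\epsilon|\leq C|\delta|^5 .$$
The coefficient of $\delta^k$, $k\geq1$, gives an equation of the form (\ref{coh}) for $\mu_k$, with a smooth right-hand side determined by $\mu_0,\dots,\mu_{k-1}$. So such a polynomial exists.

Let $|x-E|\leq3y$, with $y$ so small that $\Im\mu^\delta\geq c$ and $|\epsilon|\leq y/2$. Define $u_0=1$ and $u_{n+1}=\mu^\delta(\theta+n\omega)u_n$. Then $u$ solves the eigenvalue equation at $z$ with potential $V_n+\epsilon_n$, where $\epsilon_n:=\epsilon(\theta+n\omega,\delta)$. As in (\ref{flux}), $Q_{n-1}(u)-Q_n(u)=(y-\Im\epsilon_n)|u_n|^2$. All $Q_n(u)$ are positive, so $\sum_{n\geq1}|u_n|^2\leq C/y$. Normalize $\psi_0^+=1$. Summing the increments of the Wronskian of $u$ and $\psi^+$, and using (\ref{weyl}), we get
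$$|m^+(\theta,z)-\mu^\delta(\theta)|=\Big|\sum_{n\geq1}\epsilon_nu_n\psi^+_n\Big|\leq Cy^4\,(\Im m^+(\theta,z))^{\frac12}.$$
This shows first that $m^+$ is bounded, and then that $m^+=\sum_k\mu_k\delta^k+O(y^4)$ uniformly in $\theta$.

The polynomial $\sum_k\bar\mu_k\delta^k$ solves the same approximate equation and has negative imaginary part. The same argument on $n\leq0$ gives $m^-=\sum_k\bar\mu_k\delta^k+O(y^4)$. Cauchy's estimates on discs of radius $y/2$ now yield (\ref{reg}) in the smaller cone.
\end{proof}

\subsection{Application 2: Bloch-waves and transversality}

Two points $E,E'\in K_M$ with $|E-E'|<1/M$ are joined within their cones by a path of length $3|E-E'|$. So a function with bounded derivatives up to order four in these cones has boundary derivatives up to order three on $K_M$, and Taylor's formula holds between nearby points of $K_M$.

In particular $m_n^-(E)=\overline{m_n^+(E)}$ on $K_M$, for every $\theta$. The {\bf Bloch-wave} is defined by
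$$\phi_0:=(\Im m_0^+(E))^{-\frac12},\qquad\phi_{n+1}:=m_n^+(E)\phi_n .$$
It has flux $1$, so
\begin{equation}\label{phi}
|\phi_n|^2=\frac1{\Im m_n^+}\in[M^{-1},M],\qquad G_n(E)=\frac\ii2|\phi_n(E)|^2 .
\end{equation}
All solutions are therefore bounded, and $K_M\subset\cZ$. Proposition \ref{prop2} and (F2) give $\Sigma_\pm(H)=\cZ$ up to null sets. Lemma \ref{lemF} applies with $\chi^+=\phi$ and $\chi^-=\bar\phi$, which gives (\ref{F0}).

\begin{Proposition}\label{prop3}
Fix $\theta$. Up to a null set, $\cZ$ is a countable union of compact sets $K$, each contained in some $K_M$ and of diameter less than $1/M$, such that for $E,E'\in K$ and $n\geq1$,
\begin{gather}
\phi_n(E)=\phi_n(E')e^{\ii(E-E')\tau_n(E')}+O\left(|E-E'|+n|E-E'|^2\right),\label{b1}\\
cn|E-E'|-C\leq|\tau_n(E)-\tau_n(E')|\leq Cn|E-E'|+C,\label{b2}\\
\Big|\sum_{j=1}^n\phi_j(E)^2\Big|\leq C .\label{b3}
\end{gather}
\end{Proposition}

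\begin{proof}
We work on $K_M$. Differentiating the last equation in (\ref{weyl}) gives $\phi_n^2=\phi_{n-1}^2(m_{n-1}^+)'-\phi_n^2(m_n^+)'$, and (\ref{b3}) follows.

Let $\gamma_n(z):=-\ii\sum_{j=0}^{n-1}\log m_j^+(z)$, so that $\phi_n=\phi_0e^{\ii\gamma_n}$ on $K_M$. Its derivatives up to order four are $O(n)$ in the cones. By (\ref{flux}),
\begin{equation}\label{kotani}
2\Im\gamma_n(z)=\sum_{j=1}^n\ln\Big(1+\frac y{\Im m_j^+}\Big)+\ln\frac{\Im m_n^+}{\Im m_0^+}.
\end{equation}
We have $\gamma_n'=(\partial_y+\ii\partial_x)\Im\gamma_n$. Letting $z\to E\in K_M$ gives
$$\gamma_n'(E)=\tau_n(E)+O(1).$$
On $K_M$, $\Im\gamma_n$ is uniformly bounded and $\phi_0$ is Lipschitz. So Taylor's formula gives (\ref{b1}) and the upper bound in (\ref{b2}).

For the lower bound, let $\gamma(z):=-\ii\int_{\T^d}\log m^+(\theta',z)\,d\theta'$. By unique ergodicity $\gamma_n/n\to\gamma$ locally uniformly on $\C_+$. The bound on third derivatives then gives $\gamma_n''(E)/n\to\gamma''(E)$ on $K_M$. By (\ref{kotani}), $\Im\gamma$ is positive on $\C_+$ and vanishes on $K_M$.

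Let $E$ be a non-isolated point of $K_M$. Taylor's formula along $K_M$ shows that $\gamma'(E)$, $\gamma''(E)$, $\gamma'''(E)$ are real. Comparing with the Herglotz representation of $\gamma$, we get
$$\gamma'(E)-\frac{y^2}6\gamma'''(E)+O(y^3)=\frac{\Im\gamma(E+\ii y)}y=b+\int_\R\frac{d\nu(s)}{(s-E)^2+y^2},$$
with $b\geq0$ and $\nu$ a non-negative measure. Here $\nu\neq0$, since $0<\Re\gamma<\pi$ and $\Im\gamma>0$ rule out $\gamma=bz+b'$ with $b'$ real. Therefore
$$\gamma'''(E)=6\int_\R(s-E)^{-4}d\nu(s)>0 .$$
(For periodic operators this positivity is known; see \cite{Ko}.) It follows that the zero set of $\gamma''$ in $K_M$ is discrete, hence countable.

If $\gamma''(E_0)\neq0$, then $|\gamma_n''(E_0)|\geq cn$ for large $n$. Since $\gamma_n'''=O(n)$, we get $|\gamma_n'(E)-\gamma_n'(E')|\geq cn|E-E'|$ for these $n$ and for $E,E'$ in a fixed closed neighbourhood $K$ of $E_0$ in $K_M$. The remaining $n$ are absorbed in the constant $C$ of (\ref{b2}). Countably many such $K$ cover $K_M\cap\{\gamma''\neq0\}$.
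\end{proof}

From now on we fix $\theta$ and one such set $K$, and let $\Omega$ be the domain (\ref{Omega}) with $y_0=1/M$. Thus (\ref{reg}) holds on $\Omega$.

\section{Preservation of the absolutely continuous spectrum}

\subsection{A one-step inequality}

For $z\in\Omega$ let $u=\tilde\psi^+$, and define $A_n,B_n$ by
\begin{equation}\label{AB}
(u_n,u_{n+1})=A_n(\psi_n^+,\psi^+_{n+1})+B_n(\psi_n^-,\psi^-_{n+1}).
\end{equation}
Here $A_n\neq0$, because $\tilde m_n^+\neq m_n^-$. The equation $\tilde Hu=zu$ at the site $n$ reads
\begin{equation}\label{step}
(A_{n-1}-A_n)\psi_n^+=w_nu_n=-(B_{n-1}-B_n)\psi_n^-,\qquad w_n:=W_nG_n .
\end{equation}
Put
\begin{equation}\label{r}
r_n:=\frac{B_n\psi_n^-}{A_n\psi_n^+}=\frac{m_n^+-\tilde m_n^+}{\tilde m_n^+-m_n^-},\qquad
X_n:=\frac{|B_n|^2|Q_n(\psi^-)|}{|A_n|^2Q_n(\psi^+)}=\kappa_n|r_n|^2,
\end{equation}
where $\kappa_n:=-\Im m_n^-/\Im m_n^+$. By (\ref{green}) and (\ref{reg}),
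\begin{equation}\label{small}
c\leq\kappa_n\leq C,\qquad|\kappa_n-1|\leq Cy,\qquad|w_n|\leq C|W_n|,\qquad|\Re w_n|\leq Cy|W_n| .
\end{equation}
When $X_n<1$ we write $\Phi_n:=-\ln(1-X_n)\geq0$.

\begin{Lemma}\label{lemstep}
There are $c_0,C_0,\delta_0>0$, depending only on $M$, with the following property. If $|W_n|\leq\delta_0$ and $X_n<1$, then $X_{n-1}<1$, and
$$\ell_n:=\log\left(1+w_n(1+r_n)\right)-w_n+C_0W_n^2$$
satisfies
\begin{equation}\label{onestep}
2\Re\ell_n\geq\Phi_{n-1}-\Phi_n+c_0y\Phi_n,\qquad|\ell_n|\leq C\left(|W_n|\Phi_n^{\frac12}+W_n^2\right).
\end{equation}
\end{Lemma}

\begin{proof}
We drop the index $n$ and set $s:=1+r$. Since $X<1$, $r$ is bounded, and $|ws|\leq\frac12$ if $\delta_0$ is small. The bound on $|\ell_n|$ follows from $|r|^2\leq C\Phi_n$.

By (\ref{step}), $A_{n-1}=A_n(1+ws)$ and $B_{n-1}\psi_n^-=A_n\psi_n^+(r-ws)$. By (\ref{flux}), $Q_{n-1}(\psi^+)\geq Q_n(\psi^+)$ and $|Q_{n-1}(\psi^-)|\leq(1-c_1y)|Q_n(\psi^-)|$, with $c_1=1/M$. Hence
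\begin{equation}\label{s1}
|1+ws|^2(1-X_{n-1})\geq|1+ws|^2-\kappa|r-ws|^2+c_1y\kappa|r-ws|^2 .
\end{equation}
Expanding the squares and using (\ref{small}), we find
\begin{align*}
|1+ws|^2-\kappa|r-ws|^2&=1-X+2|s|^2\Re w+(\kappa-1)\left(2\Re(\bar rws)-|ws|^2\right)\\
&=(1-X)(1+2\Re w)+O\left(y|W||r|+yW^2\right).
\end{align*}
The error term is at most $\frac18c_1yX+CyW^2$ in absolute value. Also $\kappa|r-ws|^2\geq\frac12X-CW^2$. So the right-hand side of (\ref{s1}) is at least
$$(1-X)(1+2\Re w)+\tfrac38c_1yX-C_1yW^2 .$$
Let $a:=2\Re w-C_1yW^2$, and take $\delta_0$ so small that $C_1\delta_0^2\leq c_1/8$ and $|a|\leq\frac12$. With $c_0:=c_1/6$, we obtain
$$|1+ws|^2(1-X_{n-1})\geq(1-X)(1+a)+\tfrac14c_1yX\geq(1-X)(1+a)\Big(1+c_0y\frac X{1-X}\Big).$$
In particular $X_{n-1}<1$. Now take logarithms. We have $\ln(1+a)\geq a-a^2\geq2\Re w-2C_0W^2$ for a suitable $C_0$. Since $c_0y\leq1$, concavity gives
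$$\ln\Big(1+c_0y\frac X{1-X}\Big)\geq c_0y\ln\Big(1+\frac X{1-X}\Big)=c_0y\Phi_n .$$
This proves (\ref{onestep}).
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Fix $n_0\geq1$ such that $|W_n|\leq\delta_0$ for $n>n_0$. The functions $F_n$ below play the role of the regularized perturbation determinant in \cite{Ki}.

\begin{Proposition}\label{prop4}
For $n\geq n_0$ we have $X_n<1$ on $\Omega$, and $F_n:=\sum_{j>n}\ell_j$ is holomorphic there. For $N\geq n\geq n_0$,
\begin{equation}\label{sumrule}
|F_n|\leq\frac{C\varepsilon_n}y,\qquad\Phi_n+c_0y\sum_{j>n}\Phi_j\leq2\Re F_n,\qquad2\Re F_N\leq2\Re F_n+\Phi_N .
\end{equation}
\end{Proposition}

\begin{proof}
Suppose first that $W_j=0$ for large $j$, so that $r_j=0$ for large $j$. Downward induction with Lemma \ref{lemstep} gives $X_n<1$ for all $n\geq n_0$. Summing (\ref{onestep}) gives the middle inequality in (\ref{sumrule}). Consequently
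$$\sum_{j>n}|\ell_j|\leq\frac{c_0y}4\sum_{j>n}\Phi_j+\frac{C\varepsilon_n}y\leq\frac12\sum_{j>n}|\ell_j|+\frac{C\varepsilon_n}y ,$$
and so
\begin{equation}\label{apriori}
\Phi_n+\sum_{j>n}|\ell_j|\leq C\varepsilon_n/y .
\end{equation}

For general $W$, apply this to $W1_{(-\infty,k]}$ and let $k\to\infty$. The operators converge in norm, so each $\tilde m_j^+(z)$ converges, and by (\ref{r}) so does each $r_j(z)$. Hence $X_n<1$ and (\ref{apriori}) hold for $W$. Thus the series for $F_n$ converges locally uniformly, $\Phi_j\to0$ as $j\to\infty$, and Lemma \ref{lemstep} applies for all $j>n_0$. Summing (\ref{onestep}) over $j>n$, and over $n<j\leq N$, completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By (\ref{sumrule}) and Lemma \ref{lemH}(i), $\Phi_{n_0}(E+\ii y)$ stays bounded as $y\downarrow0$, for a.e.\ $E\in K$. Since $\kappa_{n_0}\to1$, the boundary value $r$ of $r_{n_0}$ satisfies $|r|<1$. As $m_{n_0}^-=\overline{m_{n_0}^+}$ on $K$, (\ref{r}) gives
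$$\Im\tilde m_{n_0}^+(E+\ii0)=\frac{1-|r|^2}{|1+r|^2}\,\Im m^+_{n_0}(E)>0 .$$
By Proposition \ref{prop3}, $\cZ\subset\Sigma_+(\tilde H)$ up to a null set. The reflection $n\mapsto-n$ replaces $\omega$ by $-\omega$ and preserves our assumptions, so the same holds for $\Sigma_-(\tilde H)$. The opposite inclusions are (F2). The unitary equivalence follows from Lemma \ref{lemF}.
\end{proof}

\section{Existence and completeness of the wave operators}

For a.e.\ $E\in\cZ$ let $\tilde\phi=\tilde\phi^+$ be a solution for $\tilde H$ as in Lemma \ref{lemF}. At real energies we define $A_n,B_n$ by (\ref{AB}) with $u=\tilde\phi$, $\psi^+=\phi$, $\psi^-=\bar\phi$. Computing the flux gives $|A_n|^2-|B_n|^2=1$. We fix the phase of $\tilde\phi$, and hence $\tilde\cF_+$, by requiring $A_0>0$. The main task is to prove that, for $f$ continuous on $K$ and extended by zero,
\begin{equation}\label{goal}
\left\|\tilde\cF_+^*\left(e^{-\ii Et}f\right)-\cF_+^*\left(e^{-\ii Et-\ii S_+(t,E)}f\right)\right\|\to0\qquad\text{as }t\to+\infty .
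\end{equation}

\subsection{A partition of the energies}

For large $t$ let $n(t):=\lfloor\sqrt t\rfloor$, and define $h=h(t)>0$ by $th^2=\varepsilon_{n(t)}^{1/2}+1/\ln t$. Then
\begin{equation}\label{h}
th^2\to0,\qquad\frac{\varepsilon_{n(t)}}{th^2}\to0,\qquad\frac1h\leq\sqrt{t\ln t}.
\end{equation}
Going from left to right, cover $K$ by disjoint intervals $J=[E_J,E_J+h)$ with $E_J\in K$. There are $O(1/h)$ of them. Since $K$ is compact,
\begin{equation}\label{cover}
\Big|\bigcup_JJ\setminus K\Big|\to0 .
\end{equation}
Fix $s_0\geq1$ and define the {\bf window} of $J$ by
$$\Lambda_J:=\{n\geq1:\ |\tau_n(E_J)-t|\leq s_0/h\}.$$
For large $t$, by (\ref{phi}), this is an interval of integers in $[ct,Ct]$ with $c/h\leq\#\Lambda_J\leq Cs_0/h$. By (\ref{b2}) and $th=o(1/h)$, it contains $N(t,E)$ for every $E\in J\cap K$.

A quantity indexed by $J$ will be regarded as a function on $K$, constant on each $J\cap K$. In this subsection, limits and $o(1)$ refer to convergence in measure on $K$ as $t\to+\infty$, and constants may depend on $s_0$.

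\begin{Lemma}\label{lemfreeze}
There are unimodular numbers $\zeta_J=\zeta_J(t)$ such that
\begin{equation}\label{freeze}
\frac1h\sum_{n\in\Lambda_J}W_n^2+\max_{n\in\Lambda_J}\left(|A_n(E)-\zeta_J|+|B_n(E)|\right)+|e^{-\ii S_+(t,E)}-\zeta_J|\to0 .
\end{equation}
Under {\rm(\ref{logcond})}, $e^{-\ii(S_+-S^0_+)}$ converges to a unimodular function of $E$.
\end{Lemma}

\begin{proof}
{\it Step 1: $W$ is small on the windows.} If $n\in\Lambda_J\cap\Lambda_{J'}$, the lower bound in (\ref{b2}) gives $|E_J-E_{J'}|\leq C/(th)$. So each $n$ lies in at most $C/(th^2)$ windows, and
$$\int_K\frac1h\sum_{n\in\Lambda_J}W_n^2\,dE\leq\sum_J\sum_{n\in\Lambda_J}W_n^2\leq\frac{C\varepsilon_{n(t)}}{th^2}\to0 .$$
By the Cauchy-Schwarz inequality, also $\sum_{n\in\Lambda_J}|W_n|\to0$.

\smallskip
{\it Step 2: a good site in each window.} The last two inequalities in (\ref{sumrule}), with $n=n(t)$, give
\begin{equation}\label{average}
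\frac1{\#\Lambda_J}\sum_{N\in\Lambda_J}\Re F_N(z)\leq C\,\Re F_{n(t)}(z),\qquad z\in\Omega,\ y\geq h .
\end{equation}
Let $z_J:=E_J+\ii h$. Since $F_{n(t)}\to0$ at each point of $\Omega$, Lemma \ref{lemH}(ii) and (\ref{harnack}) give $\Re F_{n(t)}(z_J)\to0$. So we can choose $N_J\in\Lambda_J$ with $\Re F_{N_J}(z_J)\to0$. Also $\upsilon(z_J)\to0$, by (\ref{ups}) and (\ref{harnack}). Apply Lemma \ref{lemH}(iii) to $F_{N_J}$ on each $J$ and sum over $J$. In view of (\ref{cover}), we get
\begin{equation}\label{osc}
F_{N_J}(E)-\ii\Im F_{N_J}(z_J)\to0 .
\end{equation}
In particular $\Phi_{N_J}(E)\leq2\Re F_{N_J}(E)\to0$. On $K$ we have $X_n=|B_n/A_n|^2$. Hence $B_{N_J}\to0$ and $|A_{N_J}|\to1$.

\smallskip
{\it Step 3: the amplitude is almost constant.} By (\ref{step}), $A_{N-1}/A_N=\exp(\ell_N+w_N-C_0W_N^2)$. Using (\ref{phi}), for a.e.\ $E\in K$ and all $N\geq n_0$,
\begin{equation}\label{amp}
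A_N(E)=\varkappa(E)\exp\Big(F_N(E)-\frac\ii2\sum_{j=1}^NW_j|\phi_j(E)|^2-C_0\varepsilon_N\Big),
\end{equation}
where $\varkappa$ is measurable and independent of $N$. Step 2 shows that $|\varkappa|=1$ a.e. The functions $|\phi_j|^2$ are uniformly Lipschitz on $K$. So for $N=N_J$ the sum in (\ref{amp}) oscillates on $J\cap K$ by at most $Ch\sqrt t\,\|W\|_{\ell^2}$, which tends to $0$. Moreover $\varkappa$ differs from its mean over $J\cap K$ by $o(1)$, as one sees by approximating it in $L^1(K)$ by continuous functions. With (\ref{osc}), this gives $A_{N_J}=\zeta_J+o(1)$ for suitable unimodular $\zeta_J$.

By (\ref{step}), $|A_{n-1}-A_n|+|B_{n-1}-B_n|\leq C|W_n|(|A_n|+|B_n|)$. So Step 1 extends $A_n=\zeta_J+o(1)$ and $B_n=o(1)$ uniformly to all $n\in\Lambda_J$.

\smallskip
{\it Step 4: the phase.} Take $N=N(t,E)\in\Lambda_J$. By the definition of $a_N$ and $b_N$, we have $A_0=a_NA_N+\bar b_NB_N$. Since $|b_N|<|a_N|$, dividing by $|a_N|$ gives $A_0/|a_N|=e^{\ii S_+}\zeta_J+o(1)$. The left-hand side is positive, so $e^{\ii S_+}\zeta_J\to1$. This proves (\ref{freeze}).

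\smallskip
{\it Step 5: the case {\rm(\ref{logcond})}.} Since $\Re F_N\geq0$, we have $|F_N'(E_J+\ii y)|\leq Cy^{-1}\Re F_N(E_J+\ii y)$ for $y\leq y_1$. Integrate from $h$ to $y_1$, and use (\ref{sumrule}), (\ref{average}) and (\ref{harnack}). For $E\in J\cap K$ this gives
$$\frac1{\#\Lambda_J}\sum_{N\in\Lambda_J}|F_N(z_J)|\leq C\varepsilon_{n(t)}+C\ln t\sup_{0<y\leq y_1}\Re F_{n(t)}(E+\ii y).$$
Now $\varepsilon_{n(t)}\ln t\to0$, so Lemma \ref{lemH}(ii) applies to $\ln t\cdot F_{n(t)}$, and the right-hand side tends to $0$. We may therefore choose $N_J$ in Step 2 with $F_{N_J}(z_J)\to0$. Then (\ref{osc}), (\ref{amp}) and Step 1 give $A_{N_J}=\varkappa e^{-\ii S_+^0}+o(1)$. Since also $A_{N_J}=e^{-\ii S_+}+o(1)$, we conclude that $e^{-\ii(S_+-S_+^0)}\to\varkappa$.
\end{proof}

By (\ref{cover}), Lemma \ref{lemfreeze} and Chebyshev's inequality, we can discard $o(1/h)$ intervals so that the following holds. Each remaining interval, which we call {\bf good}, contains a measurable set $Y_J\subset J\cap K$ such that $|Y_J|/h\to1$ and the expression in (\ref{freeze}) tends to $0$ on $Y_J$. Both limits are uniform over good $J$ and $E\in Y_J$.

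\subsection{Wave packets}

Write $\hat g(\xi):=\frac1{2\pi}\int g(s)e^{-\ii\xi s}ds$. The function whose transform is $1_{[0,1]}$ lies in the Sobolev space $H^1(\R)$. So for $0<\eta<1$ we can fix $g\in C_c^\infty(\R)$ with
$$\|\hat g-1_{[0,1]}\|_{L^2}\leq\eta,\qquad\|g\|_{H^1}\leq C,$$
where $C$ is absolute. Take $s_0$ with ${\rm supp}\,g\subset[-s_0,s_0]$. For good $J$ define
$$e_J(n):=(4\pi)^{-\frac12}h\,e^{-\ii E_Jt}\,\phi_n(E_J)\,g(s_{J,n}),\qquad s_{J,n}:=h(\tau_n(E_J)-t),$$
for $n\in\Lambda_J$, and $e_J(n):=0$ otherwise. We compare this vector with the exact packets
$$p_J:=\cF_+^*\left(e^{-\ii Et}1_{Y_J}\right),\qquad\tilde p_J:=\tilde\cF_+^*\left(e^{-\ii Et}1_{Y_J}\right).$$

\begin{Lemma}\label{lempacket}
For all sufficiently large $t$ and all good $J$,
$$\|e_J-p_J\|,\ \|\zeta_Je_J-\tilde p_J\|\leq2\eta h^{\frac12},\qquad\|(H-E_J)e_J\|,\ \|(\tilde H-E_J)e_J\|\leq Ch^{\frac32},$$
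with $C$ independent of $\eta$.
\end{Lemma}

\begin{proof}
Here $o(1)$ is uniform over good $J$ and $E\in Y_J$, for fixed $g$. Since $s_{J,n}-s_{J,n-1}=\frac h2|\phi_n(E_J)|^2$, Riemann sums give
$$\|e_J\|^2=h\left(\|\hat g\|_{L^2}^2+o(1)\right),\qquad\|e_J\|_{\ell^1}=O(1).$$
Let $E=E_J+h\xi\in Y_J$. By (\ref{b1}) and $th^2\to0$,
$$\phi_n(E)=\phi_n(E_J)e^{\ii(E-E_J)t}e^{\ii\xi s_{J,n}}+o(1),\qquad n\in\Lambda_J .$$
Insert this in (\ref{F0}). For $\cF_+$ we get a Riemann sum. For $\cF_-$ we get $h\sum_n\phi_n(E_J)^2g(s_{J,n})e^{\ii\xi s_{J,n}}$, up to a bounded factor, and this is $O(h)$ by (\ref{b3}) and summation by parts. Thus
\begin{equation}\label{transform}
\cF_+e_J(E)=e^{-\ii Et}\hat g(\xi)+o(1),\qquad\cF_-e_J(E)=o(1).
\end{equation}
Since $\|p_J\|^2=|Y_J|$, it follows that
$$\|e_J-p_J\|^2=\|e_J\|^2+|Y_J|-2\Re\int_{Y_J}e^{\ii Et}\cF_+e_J\,dE=h\left(\|\hat g-1_{[0,1]}\|^2_{L^2}+o(1)\right).$$

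By Lemma \ref{lemF} and (\ref{freeze}), $\tilde\chi_n^+=\zeta_J\phi_n+\tilde R_+\bar\zeta_J\bar\phi_n+o(1)$ for $n\in\Lambda_J$ and $E\in Y_J$. So (\ref{transform}) gives $\tilde\cF_+(\zeta_Je_J)=e^{-\ii Et}\hat g(\xi)+o(1)$ on $Y_J$. The same computation then bounds $\|\zeta_Je_J-\tilde p_J\|$.

Finally, for $\phi=\phi(E_J)$ and any sequence $v$,
$$\left((H-E_J)(\phi v)\right)_n=-\phi_{n+1}(v_{n+1}-v_n)+\phi_{n-1}(v_n-v_{n-1}).$$
We have $\sum_n|g(s_{J,n+1})-g(s_{J,n})|^2\leq Ch\|g'\|_{L^2}^2$. Hence $\|(H-E_J)e_J\|^2\leq Ch^3$. By (\ref{freeze}), $\|We_J\|^2\leq Ch^2\sum_{n\in\Lambda_J}W_n^2=o(h^3)$.
\end{proof}

The errors are added by the following almost orthogonality bound.

\begin{Lemma}\label{lemsum}
Let $T$ be bounded and self-adjoint, and let the real numbers $E_J$ be $h$-separated. For any finite family of vectors $v_J$ and any $0<\eta\leq1$,
$$\Big\|\sum_Jv_J\Big\|^2\leq6\sum_J\left(\eta^{-1}\|v_J\|^2+\eta h^{-2}\|(T-E_J)v_J\|^2\right).$$
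\end{Lemma}

\begin{proof}
Let $\Theta_J:=(\eta^{-1}+\eta h^{-2}(T-E_J)^2)^{\frac12}$. By the spectral theorem,
$$\sum_J\Theta_J^{-2}\leq2\sum_{k\geq0}(\eta^{-1}+\eta k^2)^{-1}\leq6 .$$
So for a unit vector $u$,
$$\Big|\sum_J\langle u,v_J\rangle\Big|^2\leq\sum_J\|\Theta_J^{-1}u\|^2\cdot\sum_J\|\Theta_Jv_J\|^2\leq6\sum_J\|\Theta_Jv_J\|^2 .\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Let $f$ be continuous on $K$ with $|f|\leq1$. All sums below run over good $J$. Put
$$\Psi:=\sum_Jf(E_J)\zeta_Je_J .$$
Both $\|(H-E_J)p_J\|$ and $\|(\tilde H-E_J)\tilde p_J\|$ are at most $h^{\frac32}$, and there are $O(1/h)$ intervals. Apply Lemma \ref{lemsum} once with $T=H$ and once with $T=\tilde H$. By Lemma \ref{lempacket}, for large $t$,
$$\Big\|\Psi-\sum_Jf(E_J)\zeta_Jp_J\Big\|^2\leq C\eta,\qquad\Big\|\Psi-\sum_Jf(E_J)\tilde p_J\Big\|^2\leq C\eta,$$
with $C$ independent of $\eta$. On the other hand, $|K\setminus\bigcup_JY_J|\to0$. So (\ref{freeze}) and the continuity of $f$ give, in $L^2(K)$,
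$$\sum_Jf(E_J)1_{Y_J}-f\to0,\qquad\sum_Jf(E_J)\zeta_J1_{Y_J}-e^{-\ii S_+}f\to0 .$$
The maps $\cF_+^*$ and $\tilde\cF_+^*$ are isometries. Hence the upper limit of the norm in (\ref{goal}) is at most $C\eta^{\frac12}$. As $\eta$ is arbitrary, (\ref{goal}) holds.

By Proposition \ref{prop3}, such functions $f$ span a dense subspace of $L^2(\cZ)$ as $K$ varies. Both terms in (\ref{goal}) are isometric in $f$, so (\ref{goal}) holds for all $f\in L^2(\cZ)$. Taking $f=\cF_+u$ and applying $e^{\ii t\tilde H}$, we obtain
$$e^{\ii t\tilde H}e^{-\ii tH}e^{-\ii S_+(t,H)}P_+u\to\tilde\cF_+^*\cF_+u,\qquad u\in\ell^2(\Z).$$
The Bloch-wave of the reflected operator is $(\overline{\phi_{-n}})_n$. So the reflection $n\mapsto-n$ gives the same statement with the sign $-$, for the corresponding choice of the phase of $\tilde\phi^-$. Therefore
$$\mathcal W=\tilde\cF_+^*\cF_++\tilde\cF_-^*\cF_- .$$
By Theorem \ref{thm1} and Lemma \ref{lemF}, this operator is unitary from $\mathcal H_{ac}(H)$ onto $\mathcal H_{ac}(\tilde H)$ and intertwines $H$ with $\tilde H$.

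Under (\ref{logcond}), Lemma \ref{lemfreeze} shows that $e^{\ii(S_\pm-S_\pm^0)(t,H)}P_\pm$ converges strongly to $P_\pm$ times a unimodular function of $H$. So the limit with $S^0_\pm$ also exists and has the same properties. \qed

\appendix
\section{Appendix: proof of Lemma \ref{lemC}}\label{app}

The argument is a linear version of the ``cheap trick'' of \cite{FK,AFK}: pass to the $q_n$-th iterate, where the translation is close to the identity. Let $\|\cdot\|_s$ be the $C^s$ norm, and put
$$Uu:=e^{2\ii\varphi}u(\cdot+\omega),\qquad\varphi_q:=\sum_{j=0}^{q-1}\varphi(\cdot+j\omega).$$
We use three standard facts: ${\rm dist}(q_n\omega,\Z)\leq1/q_{n+1}$; ${\rm dist}(k\omega,\Z)\geq1/(2q_{m+1})$ for $0<|k|<q_{m+1}$; and $q_{m+2}\geq2q_m$.

\smallskip
\noindent{\it Part 1. Birkhoff sums.} For every $s$,
\begin{equation}\label{DK}
\|\varphi_{q_n}-q_n\rho\|_s\leq C_s2^{-n/2}.
\end{equation}
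Indeed, the $k$-th Fourier coefficient of $\varphi_{q_n}$ is that of $\varphi$ times $D_k:=\sum_{j=0}^{q_n-1}e^{2\pi\ii jk\omega}$. If $q_m\leq|k|<q_{m+1}$ with $m\leq n$, then
$$|D_k|\leq C|k|\frac{q_{m+1}}{q_{n+1}}\leq C|k|2^{(m-n)/2}\leq Ck^22^{-n/2}.$$
If $|k|\geq q_{n+1}$, then $|D_k|\leq q_n\leq k^2/q_n\leq Ck^22^{-n/2}$. Since $\varphi$ is smooth, (\ref{DK}) follows.

\smallskip
\noindent{\it Part 2. An approximate inverse.} By (\ref{DK}) and the hypothesis on $\rho$, the function $d_n:=(1-e^{2\ii\varphi_{q_n}})^{-1}$ satisfies $\|d_n\|_s\leq C_sn^2$ for large $n$. Define
$$\mathcal T_nf:=\sum_{j=0}^{q_n-1}U^j(d_nf),\qquad\mathcal K_nf:=e^{2\ii\varphi_{q_n}}\left[(d_nf)(\cdot+q_n\omega)-d_nf\right].$$
Then $(1-U)\mathcal T_nf=(1-U^{q_n})(d_nf)=f-\mathcal K_nf$. The derivatives of $\varphi_j$ are $O(j)$, and those of $\varphi_{q_n}$ are bounded by (\ref{DK}). Hence
\begin{equation}\label{TK}
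\|\mathcal T_nf\|_s\leq C_sn^2q_n^{s+1}\|f\|_s,\qquad\|\mathcal K_nf\|_s\leq C_sn^2\min\left\{\|f\|_s,\ q_{n+1}^{-1}\|f\|_{s+1}\right\}.
\end{equation}

\smallskip
\noindent{\it Part 3. Iteration.} Fix $s\geq1$ and $l:=2s+3$. Start from a large $n_1$. Given $n_j$, put $\bar q_j:=q_{n_j+1}$, and let $n_{j+1}$ be the largest $n$ with $q_n\leq\bar q_j^2$. Then $\bar q_{j+1}>\bar q_j^2$. So $j=O(\ln\ln\bar q_j)$, and also $n_j<n_{j+1}=O(\ln\bar q_j)$. Define
$$f_1:=f,\qquad f_{j+1}:=\mathcal K_{n_j}^lf_j,\qquad u_j:=\mathcal T_{n_j}\sum_{i=0}^{l-1}\mathcal K_{n_j}^if_j,$$
so that $(1-U)u_j=f_j-f_{j+1}$. As $j\to\infty$, (\ref{TK}) gives in turn
$$\|f_j\|_{s+l}\leq(C\ln\bar q_j)^{2lj}\|f\|_{s+l}\leq\bar q_j^{\,o(1)},\qquad\|f_{j+1}\|_s\leq\bar q_j^{\,-l+o(1)},$$
$$\|u_{j+1}\|_s\leq\bar q_j^{\,2(s+1)-l+o(1)}=\bar q_j^{\,-1+o(1)}.$$
Hence $u:=\sum_ju_j$ converges in $C^s$ and solves $(1-U)u=f$.

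This solution does not depend on $s$. Indeed, if $v\in C^1$ and $Uv=v$, then $U^{q_n}v=v$, which gives $\|v\|_0\leq Cn^2q_{n+1}^{-1}\|v\|_1\to0$. So $u\in C^\infty(\T)$. \qed

\end{document}
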